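\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{setting}{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ub}{\bar u}
\newcommand{\Hb}{\bar H}

\begin{document}

\title[Exact controllability of parabolic free boundary problems]{Exact controllability of parabolic free boundary problems via Carleman estimates for moving inverse square potential wells}
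\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exact controllability to trajectories, in all dimensions, for the heat equation with strong absorption $u^q$, $0\le q<1$. This includes the parabolic obstacle problem. A control supported in a small open set steers any initial state onto any trajectory whose free boundary is regular at some time, provided the set meets each component of the positive phase. For the one-phase Stefan problem, we show that the harmonic moments of the enthalpy are the only local obstruction to exact control of both temperature and interface. The linearized operators are heat operators on moving domains, with potentials that grow like the inverse square of the distance to the boundary. The proof combines a Carleman estimate, which uses only the sign and size of such a potential, with a quantitative linearization that needs no regularity of the perturbed free boundary.
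\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the control of parabolic equations whose solutions have a free boundary. We fix the following data.

\begin{setting}
Let $D\subset\R^n$ ($n\ge1$) be a bounded, connected open set with $C^2$-boundary, let $\om\subset D$ be open and nonempty, and let $T>0$. Functions on $\om$ are extended by zero. We fix $0\le q<1$ and set $\beta:=\frac2{1-q}$. Let $g$ be the maximal monotone graph with $g(s)=|s|^{q-1}s$ for $s\ne0$. Thus $g(0)=0$ if $q>0$, and $g(0)=[-1,1]$ if $q=0$.
\end{setting}

The model equation, with a control $h$ supported in $\om$, is
\begin{equation}\label{eq.0}
\pd_tu-\De u+g(u)\ni h .
\end{equation}
For $q>0$, it describes a reactant that is consumed so quickly that it is absent from a whole region, called the \emph{dead core} \cite{AP,BSS}. For $q=0$, its nonnegative solutions solve the parabolic obstacle problem, which is the integrated form of the one-phase Stefan problem \cite{Duvaut}.

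We ask whether $h$ can bring a solution exactly onto a given trajectory, including the free boundary of that trajectory. We show that it can, in any dimension and without convexity or symmetry assumptions. The linear operators behind this question are the heat operators with inverse square potential wells studied by Biccari and Zuazua \cite{BZ} and by Enciso, Shao and Vergara \cite{ESV}. Here the wall of the well is the free boundary.

\subsection{Boundary asymptotics}

Write $\mc W:=L^2((0,T);H^2(D))\cap H^1((0,T);L^2(D))$. Fix boundary data $b\in\mc W$ and a source $F\in L^\infty(D)$. If $q>0$, we also assume $F\in C^\infty(D)$. The case $F=0$ is already of interest.

\begin{problem}[N]
Given $u_0\in L^2(D)$ and $h\in L^2((0,T)\times\om)$, solve
\begin{align*}
\pd_tu-\De u+g(u)\ni F+h&\quad\text{on }(0,T)\times D,\\
u(0)=u_0&\quad\text{on }D,\\
u=b&\quad\text{on }(0,T)\times\pd D.
\end{align*}
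\end{problem}

A \emph{trajectory} is a solution $\ub$ with $h=0$. We need its free boundary to be well behaved during one short interval of time.

\begin{definition}\label{D.reg}
A time $t_0\in(0,T]$ is \emph{regular} for $\ub$ if there are an interval $I=[t_0-\ell_0,t_0]\subset(0,T]$ with $\ell_0>0$, a constant $c>0$, and a function $y\in C^4(I\times\R^n)$ such that for all $t\in I$:
\begin{enumerate}[a)]
\item $\Om_t:=\{y(t,\cdot)>0\}$ is a nonempty subset of $D$, and $\nab y\neq0$ on $\Ga_t:=\{y(t,\cdot)=0\}$.
\item $\ub(t)\ge c\,y(t)^\beta$ on $\Om_t$, while $\ub(t)$ and $F$ vanish on $D\setminus\Om_t$.
\end{enumerate}
We call $y$ a \emph{boundary defining function}. Here and below, $\nab$ is the spatial gradient.
\end{definition}

The hypersurface $\Ga_t$ may include parts of $\pd D$. On $\Om_t$, the function $y$ is comparable to the distance $d$ to $\Ga_t$.

The exponent $\beta$ comes from the one-dimensional solution $c_qd^\beta$, where $c_q^{q-1}=\beta(\beta-1)$. The formal linearization of \eqref{eq.0} at $\ub$ is $\pd_t-\De+q\ub^{q-1}$ on $\Om_t$. For the one-dimensional solution it equals
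\[
\pd_t-\De-\frac{\sigma}{d^2},\qquad \sigma=\kappa(1-\kappa),\quad\kappa=2-\beta .
\]
Every $\sigma\le0$ occurs in this way, and the range $-\frac34<\sigma<0$ of \cite{ESV} corresponds to $0<q<\frac15$. The Neumann branch $d^{1-\kappa}=d^{\beta-1}$ is the variation produced by displacing the free boundary.

\begin{remark}\label{R.regular}
Radial steady states with a ball as dead core are regular at all times. In the Stefan problem, regular times are typical in the physical dimensions. Near a regular point in the sense of Caffarelli, the interface is smooth in $(t,x)$ and $\ub\simeq d^2$ \cite{Caff,KN}. Figalli, Ros-Oton and Serra \cite{FRS} proved that for $n\le3$, at almost every time, all interface points away from $\pd D$ and from the initial liquid are regular. Our proofs do not use these facts.
\end{remark}

\subsection{Motivation}

Null controllability with an inverse square potential at a point was proved in \cite{VZ,Erv}. For the potential $\sigma d^{-2}$, interior null controllability is due to \cite{BZ}. Boundary null controllability on convex domains was obtained in \cite{ESV}, and approximate boundary controllability on general domains in \cite{SV}. One reason given in \cite{ESV} for developing Carleman estimates is their prospective use in nonlinear problems. These results concern a fixed domain and a potential with an exact leading term. Neither feature is available when one linearizes at a moving free boundary.

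For semilinear heat equations, exact controllability to trajectories is classical when the nonlinearity is Lipschitz or mildly superlinear \cite{FI,FZ}. The proofs rely on the boundedness of the linearized potential. For the obstacle problem and for non-Lipschitz absorption, \emph{approximate} controllability was studied by D\'iaz and Ramos \cite{Diaz,DR}.

Most exact controllability results for parabolic free boundary problems are one-dimensional, so that the interface is a point \cite{FLM,GZ}. In particular, B\'arcena-Petisco, Fern\'andez-Cara and Souza \cite{BFS} proved local controllability to trajectories for the one-dimensional Stefan problem. In higher dimensions, the closest work is that of Geshkovski and Maity \cite{GM}. They treat the Stefan problem \emph{with surface tension} in a two-dimensional periodic strip, and they use Fourier series to control it locally to a flat state of rest.

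The present paper goes beyond these results in three respects:
\begin{enumerate}
\item It treats the dead core problem, the obstacle problem, and the Stefan problem without surface tension, in all dimensions.
\item The target may be a time-dependent trajectory of any shape.
\item The free boundary of the initial state need not have any regularity.
\end{enumerate}
We are not aware of earlier results on exact control of both the state and the interface for these three problems when $n\ge2$.

\subsection{Controllability of free boundaries}

Our first main result is the following.

\begin{theorem}\label{T.main}
Let $\ub$ be a trajectory with a regular time $t_0\in(0,T]$, and suppose that $\om$ meets every connected component of $\Om_{t_0}$.
\begin{enumerate}[i)]
\item For every $u_0\in L^2(D)$, there is $h\in L^2((0,T)\times\om)$ such that the solution of Problem (N) satisfies $u(T)=\ub(T)$.
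\item There are $\delta>0$ and constants $C_m$, $m\ge0$, with the following property. If $\ep:=\|u_0-\ub(0)\|_{L^2}<\delta$, then there is $h\in C^\infty_c((0,t_0)\times\om)$ with $\|h\|_{C^m}\le C_m\ep$ such that $u=\ub$ on $[t',T]$ for some $t'<t_0$. If moreover $u_0,b,F\ge0$, then $u\ge0$.
\end{enumerate}
\end{theorem}

We turn to the melting of ice, so let $q=0$. The unknown is the enthalpy $H$, which equals $0$ in the ice and $1+\theta$ in water at temperature $\theta$. Assume $b(0)=0$ and $\pd_tb\ge0$.

\begin{problem}[S]
Given $0\le H_0\in L^\infty(D)$ and $h\in L^2((0,T)\times\om)$, solve
\begin{align*}
\pd_tH-\De\theta=h,\quad\theta=(H-1)_+&\quad\text{on }(0,T)\times D,\\
H(0)=H_0&\quad\text{on }D,\\
\theta=\pd_tb&\quad\text{on }(0,T)\times\pd D.
\end{align*}
\end{problem}

We understand this problem in integrated form. The function $u:=\int_0^t\theta$ is required to lie in $\mc W$, to equal $b$ on $(0,T)\times\pd D$, and to satisfy
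\begin{equation}\label{stefan}
H=H_0+\De u+\int_0^th,\qquad\pd_tu=(H-1)_+,\qquad u(0)=0 .
\end{equation}
In particular, $H\in C([0,T];H^{-1}(D))$. When $h=0$, the function $u$ is a trajectory of Problem (N) with $F=H_0$; see Lemma \ref{L.duvaut}.

\begin{setting}[Target for Problem (S)]
Let $\Hb$ solve Problem (S) with $h=0$ and initial state $\Hb_0$, and let $\ub$ be its integrated temperature. We assume:
\begin{itemize}
\item $\ub$ is continuous on $[0,T]\times\bar D$, and $T$ is a regular time for $\ub$.
\item The final ice $\Sigma:=\{x\in\bar D:\ub(T,x)=0\}$ is the closure of its interior.
\item $\om\Subset\Om_T$, and $\om$ meets every component of $\Om_T$.
\item $\Hb_0$ is supported in a fixed compact set $K\subset\bar D\setminus\Sigma$.
\end{itemize}
An initial state $0\le H_0\in L^\infty(D)$ is \emph{admissible} if it is supported in $K$.
\end{setting}

Let $G$ be the inverse of $-\De$ on $D$ with Dirichlet conditions. We say that $k\in L^2(\om)$ \emph{balances} $H_0$ if
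\begin{equation}\label{balance}
G(H_0-\Hb_0+k)=0\quad\text{on }\Sigma .
\end{equation}
This says that $H_0+k$ and $\Hb_0$ have the same moments against the Green functions with poles in $\Sigma$, which are harmonic in the liquid. These are analogues of Richardson's conserved moments for Hele-Shaw flows \cite{Rich}. Our second main result is that, locally, they are the only obstruction.

\begin{theorem}\label{T.stefan}
In the above setting, there are $\delta,C>0$ such that the following hold for every admissible $H_0$.
\begin{enumerate}[i)]
\item If a solution of Problem (S) satisfies $H(T)=\Hb(T)$, then $k=\int_0^Th\,dt$ balances $H_0$.
\item Conversely, suppose that $k$ balances $H_0$ and that
\[
\ep:=\|H_0-\Hb_0\|_{L^{n+1}}+\|k\|_{L^\infty}<\delta .
\]
Then there is a control $h$ with $\int_0^Th\,dt=k$ and $\|h\|_{L^\infty}\le C\ep$ such that $H(T)=\Hb(T)$.
\end{enumerate}
\end{theorem}

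The equality $H(T)=\Hb(T)$ means that both the temperatures and the interfaces agree. Smallness in $L^{n+1}$ allows the initial interface to be perturbed in an arbitrarily rough way. The theorem has the following geometric consequence.

\begin{corollary}\label{C.stefan}
In the same setting:
\begin{enumerate}[i)]
\item Suppose $n=1$, or suppose that $\om$ separates $K$ from $\Sigma$, in the sense that some $\chi\in C^\infty(\bar D)$ satisfies $\chi=1$ on $K$, $\chi=0$ on $\Sigma$, and $\operatorname{supp}\nab\chi\subset\om$. Then every admissible state close enough to $\Hb_0$ in $L^{n+1}$ can be steered to $\Hb(T)$.
\item Suppose $n\ge2$ and some component of $D\setminus\bar\om$ meets the interiors of both $K$ and $\Sigma$. Then there is a smooth $\phi\ge0$, supported in $K$, such that for no $\ep>0$ can $\Hb_0+\ep\phi$ be steered to $\Hb(T)$.
\end{enumerate}
\end{corollary}

For example, consider a ball of water growing inside a block of ice, with $n\geq2$. It is locally controllable from a thin spherical shell that the interface has crossed. It is not locally controllable from a small ball at its center.

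\subsection{Global Carleman inequality}

The linear ingredient is the following estimate. Its precise form is Theorem \ref{T.carleman}.

\begin{theorem}\label{T.carleman0}
Let $\Om_t=\{y(t,\cdot)>0\}$ be a moving bounded $C^4$-domain, and suppose that $y$ has no critical points in $\bar\Om_t$ outside an open set $\om_0\Subset\Om_t$. Let $V(t,x)$ be measurable, with $0\le V\le My^{-2}$. Then solutions of $\pd_tw+\De w-Vw=0$ that vanish on $\pd\Om_t$ satisfy
\[
\iint e^{2\Phi}\big(\tau|\nab w|^2+\tau^3w^2+\tau^2y^{-2}w^2\big)\lesssim\iint_{\om_0}e^{2\Phi}\tau^3w^2,
\]
where $\tau$ and $\Phi$ are the weights \eqref{weights}.
\end{theorem}

The weights in \cite{BZ,ESV} are adapted to the potential. We use instead the smooth weight of Fursikov and Imanuvilov \cite{FI}, together with two observations. First, the antisymmetric part of the conjugated operator is a transport operator that crosses the boundary at speed $\tau$. A Hardy inequality along its flow yields the term $\tau^2y^{-2}w^2$, which dominates $V^2w^2$ wherever $\tau y$ is large. Second, in the remaining layer we use an energy estimate, in which $V$ has a good sign. Its errors lie deeper inside the domain, where the weight is much larger, so they can be absorbed.

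To pass to the nonlinear problem, we do not use an inverse function theorem, since the perturbed free boundary is unknown and may be rough. We cut off a controlled solution of the linearized equation near $\Ga_t$, and we compare it with the true solution using the monotonicity of $g$. The absorption in the dead core acts as a penalization that enforces the Dirichlet condition on $\Ga_t$. In time $\ell$, this reduces an error $\ep$ to $(e^{A/\ell}\ep)^{1+\gamma}$, for some $\gamma>0$. Repeating the step on shrinking intervals removes the error in finite time.

\begin{remark}
Iteration over shrinking time intervals goes back to Lebeau and Robbiano \cite{LR}; for nonlinear versions see \cite{LTT,ACU} and the notes \cite{Marbach}. That the obstacle problem linearizes to a Dirichlet problem on the positive phase is a classical idea; see \cite{Mignot}. What we need is this linearization with a power rate, for all $0\le q<1$.
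\end{remark}

\subsection{Further discussions}

In part i) of Theorem \ref{T.main}, the controlled solution may change sign. Suppose, however, that $\ub$ is stationary and $b,F\ge0$. By \eqref{kato} below, every uncontrolled solution converges to $\ub$ in $L^2$. Part ii) then shows that every $u_0\ge0$ can be steered to $\ub$ in large time through nonnegative states.

We do not treat targets whose free boundary is singular at all times, nor the two-phase Stefan problem. We also leave open the singular absorptions $-1<q<0$. These correspond to $0<\sigma\le\frac14$, and for them $g$ is not monotone.

\subsection{Organization of the paper}

Section \ref{S.carleman} contains the Carleman estimate, and Section \ref{S.linear} applies it to the linearized equation. Theorem \ref{T.main} is proved in Section \ref{S.nonlinear}. Theorem \ref{T.stefan} and Corollary \ref{C.stefan} are proved in Section \ref{S.stefan}.

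\section{The Carleman estimate}\label{S.carleman}

\subsection{Construction of boundary defining functions}

We first move the critical points of $y$ into the control region, as in \cite{FI}.

\begin{lemma}\label{L.y}
Assume the hypotheses of Theorem \ref{T.main}. There are open sets $\om_0\Subset\om_1\Subset\om$, and a choice of $I$ and $y$ in Definition \ref{D.reg}, such that $|I|\le1$ and
\begin{equation}\label{y}
\bar\om_1\subset\Om_t,\qquad|\nab y|\ge c>0\ \text{ on }\bar\Om_t\setminus\om_0,\qquad t\in I.
\end{equation}
\end{lemma}

\begin{proof}
The set $\Om:=\Om_{t_0}$ has finitely many components. Choose $\om_0\Subset\om_1\Subset\om\cap\Om$ so that $\om_0$ meets each of them. The critical points of $y_0:=y(t_0,\cdot)$ in $\bar\Om$ form a compact subset of $\Om$. Let $\psi\in C_c^\infty(\Om)$ equal $1$ near this set. By Sard's theorem, there is a small $p\in\R^n$ such that $y_0+\psi\,p\cdot x$ is positive in $\Om$ and has finitely many critical points there.

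Compose this function with a diffeomorphism of $\Om$, equal to the identity near $\pd\Om$, chosen so that all critical points of the composition $y_1$ lie in $\om_0$. Then $y_1-y_0\in C^4_c(\Om)$. Now replace $y$ by $y+y_1-y_0$ and shrink $I$.
\end{proof}

In this section and the next, only the following properties are used.

\begin{setting}[Moving well]
The function $y$ satisfies Definition \ref{D.reg} a) and \eqref{y}, with $|I|\le1$. The potential $V$ is measurable and satisfies
\begin{equation}\label{V}
0\le V(t,x)\le My(t,x)^{-2},\qquad t\in I,\ x\in\Om_t .
\end{equation}
Given an interval $(t_1,t_2)\subset I$ of length $\ell$, we write $Q:=\{(t,x):t_1<t<t_2,\ x\in\Om_t\}$. Constants are independent of $t_1$ and $t_2$.
\end{setting}

We also fix a smooth $\chi_0:\R\to[0,1]$ with $\chi_0=0$ on $(-\infty,1]$ and $\chi_0=1$ on $[2,\infty)$.

\subsection{Energy solutions}

We consider a control problem and its adjoint.

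\begin{problem}[C]
Given $v_1\in L^2(\Om_{t_1})$ and $h\in L^2(Q)$, solve
\[
\pd_tv-\De v+Vv=h\ \text{ on }Q,\qquad v=0\ \text{ on }\Ga_t,\qquad v(t_1)=v_1 .
\]
\end{problem}

\begin{problem}[O]
Given $w_2\in L^2(\Om_{t_2})$, solve
\[
\pd_tw+\De w-Vw=0\ \text{ on }Q,\qquad w=0\ \text{ on }\Ga_t,\qquad w(t_2)=w_2 .
\]
\end{problem}

Hardy's inequality holds uniformly in $t\in I$:
\begin{equation}\label{hardy}
\int_{\Om_t}y^{-2}\phi^2\lesssim\int_{\Om_t}|\nab\phi|^2,\qquad\phi\in H^1_0(\Om_t).
\end{equation}
Hence $V$ defines a bounded nonnegative form on $H_0^1(\Om_t)$. The flow of a vector field equal to $-\pd_ty\,\nab y/|\nab y|^2$ near $\Ga_t$ turns both problems into uniformly parabolic problems on a fixed domain. By Lions's theorem \cite{LM}, they have unique solutions, continuous in time with values in $L^2$ and square integrable with values in $H^1_0$. Since $V$ is locally bounded, their time derivatives and second spatial derivatives lie in $L^2_{\mathrm{loc}}(Q)$.

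As $V\ge0$, the norm $\|w(t)\|_{L^2}$ is nondecreasing in $t$, and the maximum principle gives
\begin{equation}\label{maxp}
\|v\|_{L^\infty}\le\|v_1\|_{L^\infty}+\|h\|_{L^\infty}.
\end{equation}
Let $\zeta$ be Lipschitz on $\bar Q$. Test the equation with $\zeta^2v$, and use \eqref{hardy} and the identity $\nab v\cdot\nab(\zeta^2v)=|\nab(\zeta v)|^2-|\nab\zeta|^2v^2$. This gives
\begin{equation}\label{local}
\int_Q\big(|\nab(\zeta v)|^2+y^{-2}\zeta^2v^2\big)\lesssim\int_{\Om_{t_1}}\zeta^2v_1^2+\int_Q\big[(|\nab\zeta|^2+|\zeta\pd_t\zeta|)v^2+\zeta^2|hv|\big],
\end{equation}
with a constant independent of $\zeta$. The same inequality holds for $w$, with $h=0$ and with the data taken at $t_2$.

\subsection{An estimate for the heat operator}

For parameters $\la,\mu\ge1$, we set
\begin{equation}\label{weights}
\tau:=\frac{\la}{t-t_1}+\frac{\la}{t_2-t},\qquad\vp:=e^{\mu y},\qquad\Phi:=\tau(\vp-B),
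\end{equation}
where $B:=1+\sup_{I\times\R^n}\vp$. Note that
\begin{equation}\label{tau}
\tau\ge\la,\qquad|\tau'|\le\la^{-1}\tau^2,\qquad|\tau''|\le2\la^{-2}\tau^3,\qquad\Phi\le-\tau .
\end{equation}
We write $P:=\pd_t+\De$ and $Q_0:=(t_1,t_2)\times\om_0$, and we define
\[
\mc I[w]:=\int_Qe^{2\Phi}\big(\tau|\nab w|^2+\tau^3w^2+\tau^2y^{-2}w^2\big),\qquad\mc O[w]:=\int_{Q_0}e^{2\Phi}\tau^3w^2 .
\]

\begin{lemma}\label{L.free}
There are $\mu,\la_0,C_0$ such that for all $\la\ge\la_0$ and $w\in C_c^\infty(Q)$,
\begin{equation}\label{free}
\mc I[w]\le C_0\Big(\int_Qe^{2\Phi}|Pw|^2+\mc O[w]\Big).
\end{equation}
\end{lemma}

\begin{proof}
Norms and inner products are those of $L^2(Q)$. With $\psi:=e^\Phi w$, we have $e^\Phi Pw=\mc S\psi+\mc A\psi$, where
\[
\mc S:=\De+|\nab\Phi|^2-\pd_t\Phi,\qquad\mc A:=X-\De\Phi,\qquad X:=\pd_t-2\nab\Phi\cdot\nab .
\]
The operator $\mc S$ is symmetric and $\mc A$ is antisymmetric.

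\smallskip\noindent\emph{Step 1: The commutator.} Integration by parts gives
\[
2\langle\mc S\psi,\mc A\psi\rangle=\int_Q4\nab^2\Phi(\nab\psi,\nab\psi)+\big[4\nab^2\Phi(\nab\Phi,\nab\Phi)-\De^2\Phi-4\nab\Phi\cdot\nab\pd_t\Phi+\pd_t^2\Phi\big]\psi^2 .
\]
Here $\nab\Phi=\mu\tau\vp\nab y$ and $\nab^2\Phi=\mu\tau\vp(\mu\nab y\otimes\nab y+\nab^2y)$. Let $N$ bound the operator norm of $\nab^2y$ on $I\times\bar D$. By \eqref{tau}, the last three terms in the bracket are bounded in absolute value by $C_\mu\la^{-1}\tau^3$. Therefore
\[
2\langle\mc S\psi,\mc A\psi\rangle\ge\int_Q-4N\mu\tau\vp|\nab\psi|^2+\big[4(\mu\tau\vp)^3|\nab y|^2(\mu|\nab y|^2-N)-C_\mu\la^{-1}\tau^3\big]\psi^2 .
\]
Next, with $m:=(4N+1)\mu\tau\vp$, we have
\begin{align*}
\|\mc S\psi\|^2&\ge-\langle\mc S\psi,m\psi\rangle-\tfrac14\|m\psi\|^2\\
&=\int_Qm|\nab\psi|^2-\big[m|\nab\Phi|^2-m\pd_t\Phi+\tfrac12\De m+\tfrac14m^2\big]\psi^2 .
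\end{align*}
Again the last three terms are bounded by $C_\mu\la^{-1}\tau^3$. Adding the two inequalities yields
\begin{align*}
\|e^\Phi Pw\|^2&\ge\|\mc A\psi\|^2+\int_Q\mu\tau\vp|\nab\psi|^2\\
&\qquad+\int_Q\big[(\mu\tau\vp)^3|\nab y|^2(4\mu|\nab y|^2-8N-1)-C_\mu\la^{-1}\tau^3\big]\psi^2 .
\end{align*}
By \eqref{y}, we can fix $\mu$ so that $4\mu|\nab y|^2\ge8N+2$ on $Q\setminus Q_0$. For large $\la$, we conclude that
\begin{equation}\label{step1}
\|\mc A\psi\|^2+\int_Q\big(\tau|\nab\psi|^2+\tau^3\psi^2\big)\lesssim\|e^\Phi Pw\|^2+\mc O[w].
\end{equation}

\smallskip\noindent\emph{Step 2: A Hardy inequality along $X$.} Let $a:=\tau/y$. Since $\mc A$ is antisymmetric,
\[
\int_Q(Xa)\psi^2=-2\langle\mc A\psi,a\psi\rangle\le2\|\mc A\psi\|\,\|a\psi\| .
\]
Now $Xa=2\mu\vp|\nab y|^2a^2+\pd_ta$, and \eqref{tau} gives $|\pd_ta|\lesssim\la^{-1}a^2$. Thus, for large $\la$, we have $Xa\gtrsim a^2$ on $Q\setminus Q_0$. On $Q_0$ we have $|Xa|+a^2\lesssim\tau^2$. It follows that
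\[
\|a\psi\|^2\lesssim\|\mc A\psi\|^2+\mc O[w].
\]
Together with \eqref{step1} and the bound $e^\Phi|\nab w|\lesssim|\nab\psi|+\tau|\psi|$, this proves \eqref{free}.
\end{proof}

\subsection{The global Carleman estimate}

We now include the potential and the boundary layer. The parameter $\mu$ remains fixed.

\begin{theorem}\label{T.carleman}
There are $\la_1$ and $C$, depending on $V$ only through $M$, such that for all $\la\ge\la_1$, every solution $w$ of Problem (O) satisfies
\[
\mc I[w]\le C\,\mc O[w].
\]
\end{theorem}

\begin{proof}
Let $\Phi_0:=\tau(1-B)$ be the value of $\Phi$ on $\Ga_t$. On $Q$, we have
\begin{equation}\label{Phi0}
\Phi_0+\tau y\le\Phi\le\Phi_0+C\tau y .
\end{equation}
Fix $R\ge1$ with $R^2\ge4C_0M^2$, and set
\[
\chi:=\chi_0\Big(\frac{\tau y}R\Big),\qquad\mc J:=\int_{Q\cap\{\tau y\le2R\}}e^{2\Phi_0}\tau^2\big(|\nab w|^2+y^{-2}w^2\big).
\]
Both $\mc I[\chi w]$ and $\mc J$ are finite, by \eqref{hardy} and \eqref{tau}.

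\smallskip\noindent\emph{Step 1: Outside the layer.} The inequality \eqref{free} applies to $\chi w$. To see this, cut off near $t_1$ and $t_2$ and mollify. The errors tend to zero because $e^\Phi\le e^{-\tau}$.

We have $P(\chi w)=V\chi w+[P,\chi]w$. On the support of $\chi$, the bound \eqref{V} gives $V^2\le M^2R^{-2}\tau^2y^{-2}$. Hence
\[
2C_0\int_Qe^{2\Phi}V^2\chi^2w^2\le\tfrac12\mc I[\chi w].
\]
The commutator is supported in $\{R\le\tau y\le2R\}$. There $|\pd_t\chi|+|\nab\chi|\lesssim\tau$ and $|\De\chi|\lesssim\tau^2$, so that
\[
|[P,\chi]w|\lesssim\tau\big(|\nab w|+y^{-1}|w|\big).
\]
On this set we also have $e^\Phi\lesssim e^{\Phi_0}$, by \eqref{Phi0}. We obtain
\begin{equation}\label{outer}
\mc I[\chi w]\le C_1\big(\mc J+\mc O[w]\big),
\end{equation}
with $C_1$ independent of $\la\ge\la_0$.

\smallskip\noindent\emph{Step 2: Inside the layer.} Let $L\ge2R$, and apply \eqref{local} to $w$ with
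\[
\zeta:=\tau e^{\Phi_0}\Big[1-\chi_0\Big(\frac{\tau y}L\Big)\Big].
\]
This function is Lipschitz and vanishes at $t_1$ and $t_2$. In this step, implicit constants are independent of both $L$ and $\la$.

The derivatives of the cutoff are supported in $Q_L:=Q\cap\{L\le\tau y\le2L\}$. Its gradient is $O(\tau/L)=O(y^{-1})$, and its time derivative is $O(\tau)$. The logarithmic derivative of $\tau e^{\Phi_0}$ is $O(\la^{-1}\tau^2)$. On the support of $\zeta$, we have $\tau\le\la^{-1}\tau^2\le4L^2\la^{-1}y^{-2}$. Consequently, for $\la\ge L^2$,
\[
|\nab\zeta|^2+|\zeta\pd_t\zeta|\lesssim L^2\la^{-1}y^{-2}\zeta^2+e^{2\Phi_0}\tau^2y^{-2}\mathbf 1_{Q_L}.
\]
If $\la/L^2$ is large, the first term is absorbed by the left-hand side of \eqref{local}. Since $\zeta=\tau e^{\Phi_0}$ on $\{\tau y\le2R\}$, we obtain
\[
\mc J\lesssim\int_{Q_L}e^{2\Phi_0}\tau^2y^{-2}w^2 .
\]
On $Q_L$, we have $\chi=1$, and $\Phi_0\le\Phi-L$ by \eqref{Phi0}. Therefore
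\begin{equation}\label{inner}
\mc J\le C_2e^{-2L}\,\mc I[\chi w].
\end{equation}

\smallskip\noindent\emph{Step 3: Completion of the proof.} Fix $L$ with $C_1C_2e^{-2L}\le\frac12$, and then take $\la_1$ large. From \eqref{outer} and \eqref{inner}, we get $\mc I[\chi w]+\mc J\lesssim\mc O[w]$. On $\{\tau y\le2R\}$, we have $e^\Phi\lesssim e^{\Phi_0}$ and $\tau^3\lesssim\tau^2y^{-2}$. Elsewhere $\chi=1$. Hence $\mc I[w]\lesssim\mc I[\chi w]+\mc J$, and the theorem follows.
\end{proof}

\section{Observability and linear controllability}\label{S.linear}

\subsection{Observability}

\begin{proposition}\label{P.obs}
Every solution of Problem (O) satisfies
\[
\|w(t_1)\|_{L^2}\le e^{C/\ell}\|w\|_{L^2(Q_0)}.
\]
Consequently, for each $v_1\in L^2(\Om_{t_1})$ there is $h\in L^2(Q_0)$ with $\|h\|_{L^2}\le e^{C/\ell}\|v_1\|_{L^2}$ such that the solution of Problem (C) satisfies $v(t_2)=0$.
\end{proposition}

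\begin{proof}
Take $\la=\la_1$ in Theorem \ref{T.carleman}. The weight $e^{2\Phi}\tau^3$ is bounded, and it is at least $e^{-C/\ell}$ on the middle half of $(t_1,t_2)$. The first claim follows, since $\|w(t_1)\|_{L^2}\le\|w(t)\|_{L^2}$.

The functional $w|_{Q_0}\mapsto-\int v_1w(t_1)$ therefore has norm at most $e^{C/\ell}\|v_1\|_{L^2}$. Let $h\in L^2(Q_0)$ represent an extension with the same norm. For every $w_2$, we then have
\[
\int v(t_2)w_2=\int v_1w(t_1)+\int_{Q_0}hw=0 .\qedhere
\]
\end{proof}

\subsection{Regular controls}

For the nonlinear problem, we need bounded solutions that decay at $\Ga_t$ with a rate.

\begin{proposition}\label{P.lin}
Suppose $V$ is smooth on $I\times\om_1$. There are $\alpha\in(0,\frac12)$ and constants $C,C_m$ with the following property. For each $v_1\in L^\infty(\Om_{t_1})$, there is $h\in C_c^\infty((t_1,t_2)\times\om_1)$ such that the solution of Problem (C) satisfies $v(t_2)=0$, and
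\begin{align}
\|h\|_{C^m}&\le C_me^{C/\ell}\|v_1\|_{L^\infty},\qquad m\ge0,\label{hbound}\\
\|v\|_{L^\infty}^2+\int_Qy^{-2\alpha}\big(|\nab v|^2+y^{-2}v^2\big)&\le e^{C/\ell}\|v_1\|_{L^\infty}^2.\label{vbound}
\end{align}
\end{proposition}

\begin{proof}
We regularize the control by the cutoff argument of \cite{BGP}. Let $v^0$ be the uncontrolled solution. Let $\hat v$ be the solution that is uncontrolled on the first third of $(t_1,t_2)$, is driven to zero on the middle third by Proposition \ref{P.obs}, and vanishes on the last third. Both are bounded in $L^\infty_tL^2_x$ by $e^{C/\ell}\|v_1\|_{L^2}$.

Take $\psi\in C_c^\infty(\om_1)$ equal to $1$ near $\bar\om_0$. Take a smooth $\vartheta(t)$ equal to $1$ on the first third and to $0$ on the last, with $\vartheta^{(j)}=O(\ell^{-j})$. Then $v:=(1-\psi)\hat v+\psi\vartheta v^0$ vanishes at $t_2$ and solves Problem (C) with
\[
h=\psi\vartheta'v^0+(2\nab\psi\cdot\nab+\De\psi)(\hat v-\vartheta v^0).
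\]
This function is supported in the middle third. The functions $v^0$ and $\hat v$ solve a homogeneous equation with smooth coefficients in $\om_1$ and $\om_1\setminus\bar\om_0$, respectively. Interior estimates thus give \eqref{hbound} up to a factor $\ell^{-j}$, with $j$ depending on $m$. Since $\ell^{-j}\le j!\,e^{1/\ell}$, the bound \eqref{hbound} follows.

The $L^\infty$-bound in \eqref{vbound} now follows from \eqref{maxp}. Finally, apply \eqref{local} with $\zeta=(y+s)^{-\alpha}$, $s>0$. We have
\[
|\nab\zeta|^2+|\zeta\pd_t\zeta|\lesssim\alpha\,y^{-2}\zeta^2,
\]
so these terms are absorbed when $\alpha$ is small. Since $y^{-2\alpha}$ is integrable, the other terms on the right-hand side are at most $C(\|v_1\|_{L^\infty}+\|h\|_{L^\infty})^2$. Letting $s\searrow0$ completes the proof.
\end{proof}

\section{Nonlinear controllability}\label{S.nonlinear}

\subsection{Solutions}

We recall some standard consequences of the monotonicity of $g$; see \cite{Brezis}. Problem (N), with any source in $L^2((0,T)\times D)$ in place of $F+h$, has a unique solution. This means that $u\in C([0,T];L^2(D))$, that $u-b\in L^2((0,T);H^1_0(D))$, and that the equation holds with $g(u)$ replaced by an $L^2$-function $\xi$ satisfying $\xi\in g(u)$ almost everywhere. If $u_0-b(0)\in H^1_0(D)$, then $u\in\mc W$.

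Let $z$ be the difference of two solutions with the same boundary data, and let $S$ be the difference of their sources. By Kato's inequality,
\begin{equation}\label{kato}
|z(t)|\le e^{(t-s)\De}|z(s)|+\int_s^te^{(t-s')\De}|S(s')|\,ds',\qquad s\le t,
\end{equation}
where $e^{t\De}$ is the Dirichlet heat semigroup of $D$.

For the rest of this section, we assume the hypotheses of Theorem \ref{T.main}, and we take $I,y,\om_0,\om_1$ from Lemma \ref{L.y}. On $\Om_t$, set
\[
V:=g'(\ub)=q\ub^{q-1}.
\]
Since $\ub\ge cy^\beta$ and $\beta(1-q)=2$, this potential satisfies \eqref{V}. It vanishes if $q=0$. If $q>0$, it is smooth on $I\times\om_1$ by interior regularity, after shrinking $I$. Thus Proposition \ref{P.lin} applies.

Let $\bar\xi\in g(\ub)$ be the selection belonging to $\ub$. By Definition \ref{D.reg} b) and the equation, $\bar\xi=0$ almost everywhere on $D\setminus\Om_t$ for $t\in I$.

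\subsection{Superlinear reduction of the error}

The following is the main step.

\begin{proposition}\label{P.step}
There are $A,\gamma>0$ and constants $C_m$ with the following property. Let $(t_1,t_2)\subset I$ have length $\ell$, and let $u(t_1)\in L^2(D)$ satisfy
\[
e^{A/\ell}\ep\le1,\qquad\ep:=\|u(t_1)-\ub(t_1)\|_{L^2}.
\]
Then there is $h\in C_c^\infty((t_1,t_2)\times\om_1)$ with $\|h\|_{C^m}\le C_me^{A/\ell}\ep$ such that the corresponding solution satisfies
\[
\|u(t_2)-\ub(t_2)\|_{L^2}\le(e^{A/\ell}\ep)^{1+\gamma}.
\]
\end{proposition}

\begin{proof}
We may assume $\ep>0$. Write $z:=u-\ub$.

\smallskip\noindent\emph{Step 1: Free evolution.} At first, we apply no control. We have $(\xi-\bar\xi)z\ge0$ everywhere, and $(\xi-\bar\xi)z=|z|^{1+q}$ on $D\setminus\Om_t$. The energy identity for $z$ then gives
\[
\int_{t_1}^{t_1+\ell/2}\int_{D\setminus\Om_t}|z|^{1+q}\le\tfrac12\ep^2 .
\]
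By this and \eqref{kato}, there is a time $t_*\in[t_1+\frac\ell4,t_1+\frac\ell2]$ such that
\begin{equation}\label{tstar}
\int_{D\setminus\Om_{t_*}}|z(t_*)|^{1+q}\le2\ell^{-1}\ep^2,\qquad\|z(t_*)\|_{L^\infty}\lesssim\ell^{-n/4}\ep .
\end{equation}

\smallskip\noindent\emph{Step 2: The control.} Let $h$ and $v$ be given by Proposition \ref{P.lin} on $(t_*,t_2)$, with initial state $z(t_*)|_{\Om_{t_*}}$. We use this $h$ in the nonlinear equation. From now on, space-time norms and integrals are taken over times $t_*<t<t_2$.

Set $E:=e^{A_0/\ell}\ep$, where $A_0$ is a large constant. By \eqref{hbound}, \eqref{vbound}, \eqref{kato} and \eqref{tstar}, we have $\|h\|_{C^m}\le C_mE$ and
\begin{equation}\label{E}
\begin{gathered}
\|v\|_{L^\infty}+\|z\|_{L^\infty}+\|z(t_*)\|_{L^\infty}\le E,\qquad\int_{D\setminus\Om_{t_*}}z(t_*)^2\le E^{3-q},\\
\iint_{\{y>0\}}y^{-2\alpha}\big(|\nab v|^2+y^{-2}v^2\big)\le E^2 .
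\end{gathered}
\end{equation}
We take $A>A_0$. Then $E\le e^{A_0-A}$, so we can make $E$ as small as we like by choosing $A$ large.

\smallskip\noindent\emph{Step 3: An approximate solution.} Define
\[
\eta:=E^{\frac1{4\beta}},\qquad\chi:=\chi_0(y/\eta),\qquad\tilde u:=\ub+\chi v .
\]
For small $E$, we have $\chi=1$ on $\om_1$. On the support of $\chi$, we have
\begin{equation}\label{positive}
\ub\ge c\eta^\beta=cE^{1/4}\ge2E .
\end{equation}
Hence $\tilde u>0$ on $\Om_t$, while $\tilde u=0$ on $D\setminus\Om_t$. Let $\tilde\xi:=g(\tilde u)$ on $\Om_t$ and $\tilde\xi:=0$ elsewhere. Then $\tilde\xi\in g(\tilde u)$, and
\[
\pd_t\tilde u-\De\tilde u+\tilde\xi=F+h+R_1+R_2,
\]
where the remainders vanish outside the support of $\chi$ and are given by
\[
R_1:=(\pd_t\chi-\De\chi)v-2\nab\chi\cdot\nab v,\qquad R_2:=g(\ub+\chi v)-g(\ub)-g'(\ub)\chi v .
\]
The term $R_1$ is supported in $\{\eta\le y\le2\eta\}$, where $|R_1|\lesssim\eta^{-1}(|\nab v|+y^{-1}|v|)$. By Taylor's formula and \eqref{positive}, we have $|R_2|\lesssim\ub^{q-2}E^2\lesssim E^{3/2}$. With \eqref{E}, this yields
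\begin{equation}\label{R}
\|R_1\|_{L^2}\lesssim\eta^{\alpha-1}E,\qquad\|R_2\|_{L^2}\lesssim E^{3/2}.
\end{equation}

\smallskip\noindent\emph{Step 4: Comparison.} The difference $r:=u-\tilde u$ vanishes on $\pd D$, and we extend it by zero. By monotonicity, $(\xi-\tilde\xi)r\ge0$. On $D\setminus\Om_t$ we have $r=u=z$, and therefore
\[
(\xi-\tilde\xi)r=|r|^{1+q}\ge E^{q-1}r^2=E^{-2/\beta}r^2\ge\eta^{-2}r^2 .
\]
The energy identity for $r$ thus gives
\begin{equation}\label{energy}
\tfrac12\|r(t_2)\|^2_{L^2}+\mc D\le\tfrac12\|r(t_*)\|_{L^2}^2+\iint(|R_1|+|R_2|)|r|,
\end{equation}
where
\[
\mc D:=\iint|\nab r|^2+\eta^{-2}\iint_{\{y\le0\}}r^2 .
\]

The second term of $\mc D$ takes the place of a boundary condition for $r$ on $\Ga_t$. Indeed, compare the values of $r$ at the levels $y=s$ and $y=s-2\eta$ along the gradient lines of $y$, for $0<s<2\eta$. This gives
\[
\iint_{\{0<y<2\eta\}}r^2\lesssim\eta^2\iint|\nab r|^2+\iint_{\{y\le0\}}r^2=\eta^2\mc D .
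\]
Also, $\|r\|^2_{L^2}\lesssim\mc D$ by Poincar\'e's inequality on $D$. By \eqref{R}, the last term in \eqref{energy} is therefore at most $C(\eta^\alpha E+E^{3/2})\mc D^{1/2}$.

At the initial time, $r(t_*)=(1-\chi)z(t_*)$, so \eqref{E} gives $\|r(t_*)\|_{L^2}^2\lesssim\eta E^2+E^{3-q}$. At the final time, $v(t_2)=0$, so $r(t_2)=z(t_2)$. We conclude that
\[
\|z(t_2)\|_{L^2}^2\lesssim\eta E^2+E^{3-q}+\eta^{2\alpha}E^2+E^3\lesssim E^{2+2\gamma},\qquad\gamma:=\frac{\alpha}{4\beta}.
\]
Increasing $A$ absorbs the implicit constant.
\end{proof}

\subsection{Local controllability}

\begin{proof}[Proof of Theorem \ref{T.main} ii)]
Let $\rho:=1+\frac\gamma2$. Let $s_0$ be the left endpoint of $I$, and set $s_{j+1}:=s_j+\ell\rho^{-j}$. We fix $\ell>0$ so small that $t':=\lim s_j<t_0$. We apply no control on $(0,s_0)$, and on each $(s_j,s_{j+1})$ we apply the control $h_j$ of Proposition \ref{P.step}. Set
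\[
E_j:=e^{A\rho^j/\ell}\|u(s_j)-\ub(s_j)\|_{L^2}.
\]
By \eqref{kato}, we have $E_0\le e^{A/\ell}\ep$. Choose $\delta$ so small that $E_0\le\frac12$ and $e^{A\rho/\ell}E_0^{\gamma/2}\le1$.

We claim that $E_j\le E_0^{\rho^j}$ for all $j$. If this holds for some $j$, then Proposition \ref{P.step} is applicable on $(s_j,s_{j+1})$, and
\[
E_{j+1}\le e^{A\rho^{j+1}/\ell}E_j^{1+\gamma}\le\big(e^{A\rho/\ell}E_0^{\gamma/2}\big)^{\rho^j}E_0^{\rho^{j+1}}\le E_0^{\rho^{j+1}}.
\]
This proves the claim. It follows that $\sum_j\|h_j\|_{C^m}\lesssim C_mE_0$ for every $m$. Hence $h:=\sum_jh_j$ is smooth, is supported in $[s_0,t']\times\bar\om_1$, and satisfies the stated bounds. By continuity, $u(t')=\ub(t')$, and by uniqueness, $u=\ub$ afterwards.

Finally, suppose $u_0,b,F\ge0$. By \eqref{kato}, we have $|u-\ub|\lesssim\ep$ for $t\ge s_0$. So if $\delta$ is small, then $u>0$ on the support of $h$. Testing the equation with $\min(u,0)$ now shows that $u\ge0$.
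\end{proof}

\subsection{Global controllability}

We use the following classical result \cite[Chapter I]{FI}. Let $\mc G(t,x,s)$ be measurable in $(t,x)$ and $C^1$ in $s$, with $\mc G(t,x,0)=0$ and $\pd_s\mc G$ bounded. Then on any time interval, and for any initial state in $L^2(D)$, there is an $L^2$-control $h$ supported in $\om$ that drives the solution of
\[
\pd_tz-\De z+\mc G(t,x,z)=h,\qquad z|_{\pd D}=0,
\]
to zero.

\begin{proof}[Proof of Theorem \ref{T.main} i)]
Let $t_1:=t_0/2$, and let $\delta$ be given by part ii) on the interval $[t_1,T]$. Fix $0<\ell<t_1$ with $2\ell|D|^{1/2}<\delta$, and apply no control before $t_1-\ell$.

The smooth function $g_1(s):=s(1+s^2)^{(q-1)/2}$ satisfies $0\le g_1'\le1$ and $|g-g_1|\le1$. On $[t_1-\ell,t_1]$, let $u^1$ and $\ub^1$ solve the equation with $g_1$ in place of $g$. They start from $u(t_1-\ell)$ and $\ub(t_1-\ell)$, and they have controls $h$ and $0$, respectively. Apply the above result with $\mc G(t,x,s)=g_1(\ub^1+s)-g_1(\ub^1)$. This provides $h$ such that $u^1(t_1)=\ub^1(t_1)$, and we use the same $h$ in Problem (N).

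Both $u$ and $\ub$ solve the equation for $g_1$ with an additional source bounded by $1$. By \eqref{kato}, which also holds for $g_1$, we have $|u-u^1|\le\ell$ and $|\ub-\ub^1|\le\ell$. Hence $\|u(t_1)-\ub(t_1)\|_{L^2}<\delta$, and part ii) completes the proof.
\end{proof}

\section{The Stefan problem}\label{S.stefan}

Throughout this section, $q=0$.

\subsection{Reduction to the obstacle problem}

We need a version of Duvaut's transformation \cite{Duvaut} that allows for a control.

\begin{lemma}\label{L.duvaut}
Problem (S) has at most one solution. Moreover, let $f:=\int_0^th$, and let $u$ solve
\begin{equation}\label{obstacle}
\pd_tu-\De u+g(u)\ni H_0+f,\qquad u(0)=0,\qquad u|_{\pd D}=b .
\end{equation}
Suppose that $f=0$ for small $t$, and that for all small $s>0$,
\begin{equation}\label{mono}
u(t+s,x)\ge u(t,x)\quad\text{a.e.\ on the set where}\quad f(t+s,x)\ne f(t,x).
\end{equation}
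Then $H:=H_0+f+\De u$ solves Problem (S). If $h=0$, then also $H\ge\mathbf 1_{\{u>0\}}$ almost everywhere.
\end{lemma}

\begin{proof}
Let $z$ be the difference of the integrated temperatures of two solutions. By \eqref{stefan} and the monotonicity of $(\,\cdot-1)_+$, we have $\pd_tz\,\De z\ge0$. Hence $\frac{d}{dt}\|\nab z\|_{L^2}^2\le0$, and $z=0$.

Now let $u$ solve \eqref{obstacle}. Since $H_0,b\ge0$, we have $u(s)\ge0$ for small $s$. Thus $z_s:=u(\cdot+s)-u$ is nonnegative at $t=0$ and on $\pd D$. Test its equation with $\min(z_s,0)$. The term coming from $g$ has a good sign, and the source term vanishes by \eqref{mono}. Therefore $z_s\ge0$, so that $\pd_tu\ge0$ and $u\ge0$.

By \eqref{obstacle}, we have $H=\pd_tu+\xi$ with $\xi\in g(u)$. Where $u>0$, this gives $H=\pd_tu+1\ge1$. Almost everywhere on $\{u=0\}$, we have $\pd_tu=\De u=0$, and hence $H=H_0+f=\xi\le1$. In both cases, $\pd_tu=(H-1)_+$. The last claim also follows from these two formulas.
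\end{proof}

\subsection{The moment condition is necessary}

\begin{proof}[Proof of Theorem \ref{T.stefan} i)]
Let $u$ be the integrated temperature of $H$. Let $D'$ be a ball compactly contained in the interior of $\Sigma$. On $D'$, the function $H$ solves Problem (S) without control, with $u$ itself in the role of $b$. Lemma \ref{L.duvaut}, applied on $D'$, shows that $H\ge\mathbf 1_{\{u>0\}}$ there.

Since $u$ is nondecreasing in $t$, we can let $t\nearrow T$ to obtain $H(T)\ge\mathbf 1_{\{u(T)>0\}}$ as distributions on $D'$. On the other hand, $H(T)=\Hb(T)=\Hb_0+\De\ub(T)=0$ on $D'$. Hence $u(T)=0$ on $D'$.

Thus $Z:=u(T)-\ub(T)\in H^1_0(D)$ vanishes on the interior of $\Sigma$. By \eqref{stefan} and the equality $H(T)=\Hb(T)$, we have $-\De Z=H_0-\Hb_0+k$. In particular, $Z$ is continuous near $\Sigma$, and \eqref{balance} follows.
\end{proof}

\subsection{The moment condition is sufficient}

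\begin{proof}[Proof of Theorem \ref{T.stefan} ii)]
Let $Z:=G(H_0-\Hb_0+k)$, so that $\|Z\|_{L^\infty}\lesssim\ep$. We will steer the integrated temperature to $\ub+Z$.

\smallskip\noindent\emph{Step 1: The support of $Z$.} Each point of $\Sigma$ has a small neighborhood whose closure avoids $K\cup\bar\om$ and whose intersection with $D$ is connected. On this intersection, $Z$ is harmonic, and by \eqref{balance} it vanishes on an open subset. Hence $Z=0$ on a relatively open neighborhood $U$ of $\Sigma$ in $\bar D$. This set does not depend on $H_0$ or $k$, and we may assume $\bar U\cap\bar\om=\emptyset$.

Choose an open set $\om'$ with $\om\Subset\om'\Subset D\setminus\bar U$. By the continuity of $\ub$, we can fix a small $\ell>0$ such that
\begin{equation}\label{lower}
\ub\ge c>0\quad\text{on }[T-3\ell,T]\times(\bar D\setminus U).
\end{equation}

\smallskip\noindent\emph{Step 2: Control of the obstacle problem.} Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le T-2\ell$ and to $1$ for $t\ge T-\ell$. On $[0,T-\ell]$, let $u$ solve \eqref{obstacle} with $f=\vartheta k$. By \eqref{kato}, we have $\|u-\ub\|_{L^\infty}\lesssim\ep$ on this interval.

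Next, apply Theorem \ref{T.main} ii) on $[T-\ell,T]$, with $F=\Hb_0$ and initial state $u(T-\ell)-Z$. We obtain $f_1\in C_c^\infty((T-\ell,T)\times\om)$ with $\|f_1\|_{C^1}\lesssim\ep$, and a solution of
\[
\pd_t\tilde u-\De\tilde u+g(\tilde u)\ni\Hb_0+f_1
\]
that coincides with $\ub$ for $t$ near $T$. Again $\|\tilde u-\ub\|_{L^\infty}\lesssim\ep$, by \eqref{kato}.

Define $u:=\tilde u+Z$ on $[T-\ell,T]$. On $U$, we have $u=\tilde u$. Outside $U$, both functions are positive by \eqref{lower}, provided $\delta$ is small. Thus $g(u)=g(\tilde u)$ everywhere. Since $-\De Z=H_0-\Hb_0+k$, it follows that $u$ solves \eqref{obstacle} on all of $[0,T]$, with $f:=\vartheta k+f_1$. We set $h:=\pd_tf$. Then $\|h\|_{L^\infty}\lesssim\ep$ and $\int_0^Th\,dt=k$.

\smallskip\noindent\emph{Step 3: Return to the Stefan problem.} It remains to check \eqref{mono}. The temperature $\pd_t\ub$ is nonnegative and solves the heat equation on $\{\ub>0\}$. Suppose it vanished at a point $(t,x)$ of this set, with $x\in D$. By the strong maximum principle, it would vanish at all earlier points $(s,x)$ of the set, which would force $\ub(t,x)=0$. Hence $\pd_t\ub\ge c'>0$ on $[T-3\ell,T]\times\bar\om$.

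On $(T-3\ell,T)\times\om'$, both $u$ and $\ub$ are positive. There, $z:=u-\ub$ satisfies $\|z\|_{L^\infty}\lesssim\ep$ and
\[
(\pd_t-\De)z=H_0-\Hb_0+f,\qquad(\pd_t-\De)\pd_tz=h .
\]
Interior estimates for the first equation bound $\pd_tz$ locally in $L^2$ by $C\ep$. The second equation then gives $|\pd_tz|\lesssim\ep$ on $(T-\frac52\ell,T)\times\om$. If $\delta$ is small, we conclude that $\pd_tu>0$ on this set. As $f$ vanishes outside $(T-2\ell,T]\times\om$, the condition \eqref{mono} holds for $s<\ell/2$.

By Lemma \ref{L.duvaut}, the function $H=H_0+f+\De u$ solves Problem (S). For $t$ near $T$, we have
\[
H=H_0+k+\De\ub+\De Z=\Hb_0+\De\ub=\Hb .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.stefan}]
For part i), it suffices to find a balancing $k$ with $\|k\|_{L^\infty}\lesssim\|H_0-\Hb_0\|_{L^{n+1}}$.

Suppose first that $\om$ separates $K$ from $\Sigma$. Let $Z_0:=G(H_0-\Hb_0)$, which lies in $W^{2,n+1}(D)\subset C^1(\bar D)$, and set $k:=-2\nab\chi\cdot\nab Z_0-Z_0\De\chi$. Then $G(H_0-\Hb_0+k)=\chi Z_0$, which vanishes on $\Sigma$.

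If $n=1$, then $\Om_T$ is a finite union of intervals, each of which meets $\om$. Choose $k$ in a fixed finite-dimensional subspace of $C_c^\infty(\om)$ so that $H_0-\Hb_0+k$ is orthogonal to $1$ and $x$ on each interval. Integrating twice shows that $G(H_0-\Hb_0+k)$ vanishes outside these intervals.

For part ii), let $\mc C$ be the given component. Let $\phi\ge0$ be smooth, have integral $1$, be radial about a point $x_1$, and be supported in a closed ball about $x_1$ contained in $\mc C\cap K$. Outside this ball, the mean value property shows that $G\phi$ equals the Green function $G(\cdot,x_1)$.

Suppose that $k$ balances $\Hb_0+\ep\phi$. The function $\ep G(\cdot,x_1)+Gk$ is then harmonic on the connected set $\mc C\setminus\{x_1\}$ and vanishes on an open subset. It therefore vanishes identically there. This is impossible, because near $x_1$ the function $Gk$ is bounded and $G(\cdot,x_1)$ is not. The claim now follows from Theorem \ref{T.stefan} i).
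\end{proof}

\end{document}
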